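\documentclass{article}
\usepackage{amsmath, amsfonts, amsthm, amssymb}

\numberwithin{equation}{section}
\newtheorem{thm}{Theorem}[section]
\newtheorem{lma}[thm]{Lemma}
\newtheorem{cor}[thm]{Corollary}
\newtheorem{defn}[thm]{Definition}
\newtheorem{prop}[thm]{Proposition}
\newtheorem{ques}[thm]{Question}

\renewcommand{\geq}{\geqslant}
\renewcommand{\leq}{\leqslant}
\newcommand{\R}{\mathbb{R}}
\newcommand{\E}{\mathbb{E}}
\newcommand{\Prob}{\mathbb{P}}
\newcommand{\K}{\mathbb{K}}
\newcommand{\ubd}{\overline{\dim}_{\mathrm B}}
\newcommand{\lbd}{\underline{\dim}_{\mathrm B}}
\newcommand{\bd}{\dim_{\mathrm B}}
\DeclareMathOperator{\Lip}{Lip}
\DeclareMathOperator{\hgt}{ht}
\DeclareMathOperator{\err}{err}

\title{Box dimensions of inhomogeneous self-similar sets without separation conditions}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
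We compute the upper and lower box dimensions of inhomogeneous self-similar sets with arbitrary overlaps. The formulae hold for every system on the line, and for every strongly irreducible system on $\R^d$ with no common fixed point. Irreducibility is enough when $d\leq3$, but not when $d=4$. The main steps are a proof of the exact overlaps conjecture for irreducible self-similar measures in every dimension, and a variational principle for the growth of a semigroup of similarities.
\end{abstract}

\section{Introduction}

Fraser \cite{Fr} bounded the upper box dimension of an inhomogeneous self-similar set in terms of the similarity dimension of the system, and asked whether the true dimension of the homogeneous attractor can be used instead. This is known to fail in general. We prove that it never fails on the line, and that in higher dimensions it can fail only if the maps share a fixed point or preserve a finite family of proper subspaces of directions. Under the same hypotheses we find the lower box dimension. We make no separation, genericity or arithmetic assumption.

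\subsection{Inhomogeneous attractors}

Let $\mathbb I=\{S_1,\dots,S_N\}$ be an iterated function system (IFS) of contracting similarities of $\R^d$, and let $C\subset\R^d$ be compact. The \emph{inhomogeneous attractor} with condensation set $C$ is the unique non-empty compact set satisfying
\[
F_C=\bigcup_{i=1}^NS_i(F_C)\ \cup\ C.
\]
Let $\Gamma$ be the semigroup of maps generated by $\mathbb I$ and the identity. Then $F_C=F_\emptyset\cup\bigcup_{g\in\Gamma}g(C)$. The Hausdorff and box dimensions of the homogeneous attractor $F_\emptyset$ always agree \cite{Fa}. Writing $s$ for the similarity dimension, the main theorem of \cite{Fr} is
\begin{equation}\label{old}
\max\{\bd F_\emptyset,\ubd C\}\ \leq\ \ubd F_C\ \leq\ \max\{s,\ubd C\}.
\end{equation}
The following is \cite[Question 2.4]{Fr}.

\begin{ques}\label{q}
Is the first inequality in \eqref{old} an equality even when $\bd F_\emptyset<s$?
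\end{ques}

Baker, Fraser and M\'ath\'e \cite{BFM} found two kinds of counterexample: planar systems whose linear parts preserve a line, and systems in dimension $d\geq3$ with a common fixed point. They also improved the upper bound in \eqref{old}, and gave a positive answer under the weak separation property. Versions of \eqref{old} for more general maps appear in \cite{Bu,Wu}. For the lower box dimension, \cite{Fr} gives only bounds. An exact formula under separation conditions is due to Orgov\'anyi and Rutar \cite{OR}, following related work of Banaji and Rutar \cite{BR}.

Question \ref{q} is closely tied to the exact overlaps conjecture. After Hochman's work under exponential separation \cite{H1,H2}, the conjecture was recently proved on the line by OpenAI \cite{OAI} and by Kittle and Kogler \cite{KK}; see also Rapaport \cite{Ra}. Kittle and Kogler note that their method extends to virtually solvable rotation groups, and they leave general rotation groups open. Two things are therefore missing for our purposes, and we supply both. One is the case of general rotation groups. The other, needed even on the line, is a passage from measures to sets in the presence of exact overlaps.

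\subsection{Basic definitions and notation}

We write a similarity as $g(x)=\Lip(g)R_gx+g(0)$ with $R_g\in O(d)$. The \emph{rotation group} of $\mathbb I$ is the group generated by the $R_{S_i}$. We call $\mathbb I$ \emph{irreducible} if this group acts irreducibly on $\R^d$, and \emph{strongly irreducible} if all its finite index subgroups do. We call $\mathbb I$ \emph{non-trivial} if the $S_i$ have no common fixed point.

\begin{defn}
The IFS $\mathbb I$ is \emph{admissible} if $d=1$, or if it is non-trivial and strongly irreducible, or if it is non-trivial and irreducible with finite rotation group.
\end{defn}

Let $N_\delta(E)$ be the least number of sets of diameter at most $\delta$ needed to cover $E$. The \emph{growth exponent} of $\mathbb I$ is
\[
s^*=\inf\Big\{t:\sum_{g\in\Gamma}\Lip(g)^t<\infty\Big\}.
\]
The sum is over maps rather than words, so $s^*\leq s$ is a similarity dimension which discounts exact overlaps; compare \cite{BFM}. For a finitely supported probability measure $\mu$ on contracting similarities, put
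\[
h(\mu)=\lim_{n\to\infty}\frac{H(\mu^{*n})}{n},\qquad \chi(\mu)=-\int\log\Lip(g)\,d\mu(g),
\]
where $H$ is Shannon entropy. The self-similar measure $\nu=\int g\nu\,d\mu(g)$ is exact dimensional \cite{FH}.

\section{Results}

Throughout this section $C\subset\R^d$ is an arbitrary non-empty compact set.

\subsection{Upper box dimension}

\begin{thm}\label{main}
If $\mathbb I$ is admissible, then
\[
\ubd F_C=\max\{\bd F_\emptyset,\ \ubd C\}.
\]
\end{thm}

\begin{cor}
The answer to Question \ref{q} is yes for every IFS of similarities of $\R$, and for every non-trivial irreducible IFS of similarities of $\R^2$ or $\R^3$.
\end{cor}

\begin{proof}
The closure of an infinite irreducible subgroup of $O(2)$ or $O(3)$ contains $SO(2)$ or $SO(3)$, respectively. Such a subgroup is therefore strongly irreducible.
\end{proof}

By \cite{BFM}, neither irreducibility nor non-triviality can be dropped from Theorem \ref{main}. It is tempting to guess that these two conditions always suffice, but they do not.

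\begin{prop}\label{example}
There are a non-trivial irreducible IFS of similarities of $\R^4$ and a compact set $C$ with $\bd F_\emptyset<\bd C<\lbd F_C$.
\end{prop}

We prove Theorem \ref{main} in Section \ref{secbox} and Proposition \ref{example} in Section \ref{secex}.

\subsection{Lower box dimension}

In fact we determine the whole covering function of $F_C$, up to a subpolynomial factor. Put $\alpha=\bd F_\emptyset$ and
\[
\Psi(\delta)=\sup_{\delta\leq r\leq1}r^{-\alpha}N_{\delta/r}(C).
\]

\begin{thm}\label{lower}
If $\mathbb I$ is admissible, then $N_\delta(F_C)=\delta^{o(1)}\Psi(\delta)$ as $\delta\to0$. In particular,
\[
\lbd F_C=\liminf_{\delta\to0}\ \sup_{0\leq p\leq1}\Big((1-p)\alpha+\frac{\log N_{\delta^p}(C)}{-\log\delta}\Big).
\]
\end{thm}

Thus both box dimensions of $F_C$ depend on an admissible IFS only through the number $\bd F_\emptyset$. The proof is in Section \ref{secbox}.

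\subsection{The homogeneous attractor}

The results above rest on the following theorem, which allows exact overlaps.

\begin{thm}\label{sets}
If $\mathbb I$ is admissible, then $\bd F_\emptyset=\min\{d,s^*\}$.
\end{thm}

For $d=1$ and systems with no exact overlaps, this is \cite[Corollary 1.2]{KK}. We deduce it from two further results.

\begin{thm}\label{measures}
Let $\mu$ be a probability measure whose support is a non-trivial irreducible IFS of similarities of $\R^d$. Then its self-similar measure satisfies
\[
\dim\nu=\min\{d,\ h(\mu)/\chi(\mu)\}.
\]
\end{thm}

\begin{prop}\label{var}
Let $\mathbb I$ be admissible and non-trivial, and let $t<s^*$. There is a probability measure $\mu$, whose support is a non-trivial irreducible IFS contained in $\Gamma$, such that $h(\mu)/\chi(\mu)\geq t$.
\end{prop}

These are proved in Sections \ref{secmeas} and \ref{secvar}. The new case of Theorem \ref{measures} is that of a rotation group which is not virtually solvable.

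\begin{proof}[Proof of Theorem \ref{sets}]
Covering $F_\emptyset$ by sets $g(F_\emptyset)$ gives $\bd F_\emptyset\leq\min\{d,s^*\}$. If $\mathbb I$ is non-trivial, Proposition \ref{var} and Theorem \ref{measures} give the reverse inequality. Otherwise $d=1$ and $\Gamma$ is commutative, so $s^*=0$.
\end{proof}

\section{Proofs}

\subsection{Preliminary results and notation}

We identify affine maps of $\R^d$ with $(d+1)\times(d+1)$ matrices, and use the same letter for a word and for the map it represents. The length of a word $w$ is $|w|$, and the closed $r$-neighbourhood of a set $A$ is $A^{(r)}$. Mutual information is denoted by $I$ and relative entropy by $D(\cdot\|\cdot)$. The letter $c$ denotes positive constants, which may change from line to line.

Let $Z$ be a standard Gaussian vector in $\R^d$, independent of everything else. For a random vector $Y$ we write $Y_t=Y+tZ$.

\begin{lma}\label{info}
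Let $g$ be a random affine map taking finitely many values, let $X$ be an independent bounded random vector, and put $Y=g(X)$ and $J(t)=I(g;Y_t)$.
\begin{itemize}
\item[(1)] $J$ is non-increasing and $0\leq J\leq I(g;Y)$.
\item[(2)] If $(g,V)$ is independent of $X$ and $t<t'$, then
\[
J(t)-J(t')\geq I(g;Y_t\mid V)-I(g;Y_{t'}\mid V).
\]
\item[(3)] If any two values of $g$ differ by at most $\rho$ on the support of $X$, then $J(t)\leq\rho^2/(2t^2)$.
\end{itemize}
\end{lma}

\begin{proof}
We can realise $Y_{t'}$ by adding independent noise to $Y_t$, so (1) is the data processing inequality. For (2), write $J(t)=I(V;Y_t)+I(g;Y_t\mid V)$ and apply data processing to the first term. For (3), use $J(t)\leq I(g;Y_t\mid X)$, convexity of relative entropy, and the formula for the relative entropy of two Gaussians.
\end{proof}

\subsection{Proof of Theorems \ref{main} and \ref{lower}}\label{secbox}

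We assume Theorem \ref{sets}. Fix $\varepsilon>0$, and note that $\Psi(\delta)\geq\delta^{-\alpha}$. If $\alpha=d$, then trivially $N_\delta(F_C)=O(\Psi(\delta))$. Otherwise $\alpha=s^*$. The sets $g(C)$ with $\Lip(g)<\delta$ lie within $O(\delta)$ of $F_\emptyset$, so
\begin{align*}
N_\delta(F_C)&\leq O(N_\delta(F_\emptyset))+\sum_{g\in\Gamma:\ \Lip(g)\geq\delta}N_{\delta/\Lip(g)}(C)\\
&\leq O(\delta^{-\alpha-\varepsilon})+\delta^{-\varepsilon}\Psi(\delta)\sum_{g\in\Gamma}\Lip(g)^{\alpha+\varepsilon}\ =\ O(\delta^{-\varepsilon}\Psi(\delta)).
\end{align*}

Conversely, let $\delta\leq r\leq1$ and $b=2\,\mathrm{diam}(F_C)+2$. Choose a $br$-separated subset of $F_\emptyset$ with at least $cr^{-\alpha+\varepsilon}$ points. Each of them lies in some $g(F_\emptyset)$ with $r\min_i\Lip(S_i)<\Lip(g)\leq r$. The corresponding sets $g(C)$ are more than $\delta$ apart, and each satisfies $N_\delta(g(C))\geq cN_{\delta/r}(C)$. Hence $N_\delta(F_C)\geq c\delta^\varepsilon\Psi(\delta)$, which proves Theorem \ref{lower}.

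Theorem \ref{main} follows, because $\Psi(\delta)=O(\delta^{-t})$ for every $t>\max\{\alpha,\ubd C\}$. \hfill\qed

\subsection{Proof of Theorem \ref{measures}}\label{secmeas}

In this section $\alpha=\dim\nu$, $h=h(\mu)$, $\chi=\chi(\mu)$, $F=\mathrm{supp}\,\nu$, and $N$ is the size of the support of $\mu$. Let $g$ be the product of $n$ independent samples of $\mu$, let $X'\sim\nu$ be independent of them, and put $X=g(X')\sim\nu$. Let $\xi$ record $\Lip(g)$ together with the cube containing $g(0)$ in the grid of mesh $\Lip(g)$. We write $\mathcal D_T$ for the dyadic partition of mesh $2^{-T}$.

\begin{lma}\label{start}
We have $H(g\mid\xi)=(h-\alpha\chi)n+o(n)$ and $I(g;X\mid\xi)=o(n)$.
\end{lma}

\begin{proof}
The ratio $\Lip(g)$ takes at most $(n+1)^N$ values, $\E|\log\Lip(g)+\chi n|=O(\sqrt n)$, and $|X-g(0)|=O(\Lip(g))$. Hence $H(\xi\mid X)=O(\log n)$, and $H(\xi)$ is within $o(n)$ of the entropy of $\nu$ at scale $e^{-\chi n}$. So $H(\xi)$ and $I(\xi;X)$ both equal $\alpha\chi n+o(n)$. This gives the first claim.

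Next, $I(g;X)$ is the limit as $T\to\infty$ of
\[
H(\nu,\mathcal D_T)-\E H(g\nu,\mathcal D_T)=H(\nu,\mathcal D_T)-\E H(\nu,\mathcal D_{T+\lfloor\log_2\Lip(g)\rfloor})+O(1).
\]
Averaging over $T$ gives $I(g;X)=\alpha\chi n+O(1)$. Subtracting $I(\xi;X)$ gives the second claim.
\end{proof}

In particular $\alpha\leq h/\chi$. From now on we assume that $\alpha<d$, and we must show that $H(g\mid\xi)=o(n)$. As in \cite{OAI,Ra}, we do this by adding up information gained at different scales.

\subsubsection*{Sets which are thin on every line}

The proof of the next lemma uses Hochman's method of component measures \cite{H1,H2}.

\begin{lma}\label{thin}
There are $c_0,M_0>0$ with the following property. Whenever $M\geq M_0$ and $0<r\leq1/M$, there is a set $A=A(r,M)$ with $\nu(A)\geq c_0$ such that every line segment of length $Mr$ meets $A^{(4r)}$ in a set of length at most $M^{1-c_0}r$.
\end{lma}

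\begin{proof}
In this proof entropy is measured in bits. Let $m$ be a large integer. Constants are independent of $m$ unless indicated. For a unit vector $e$, let $\pi_e$ be the orthogonal projection onto $e^\perp$.

\emph{Step 1: two entropy bounds.} Let $T'\geq T\geq0$. Write $\nu$ as an average of measures $w\nu$ with $\Lip(w)\asymp2^{T-T'}$. Concavity gives $H(\nu,\mathcal D_{T'+m}\mid\mathcal D_{T'})\geq H(\nu,\mathcal D_{T+m}\mid\mathcal D_T)-O(1)$. Averaging over $T'$, we obtain
\begin{equation}\label{ent1}
H(\nu,\mathcal D_{T+m}\mid\mathcal D_T)\leq\alpha m+O(1)\qquad(T\geq0).
\end{equation}

Put $b(e)=m+H(\pi_e\nu,\mathcal D_m)-H(\nu,\mathcal D_m)$, so that $b\geq-O(1)$. For $j\leq d$, concavity gives $b(e)\geq\int b(R_w^{-1}e)\,d\mu^{*j}(w)-O(1)$. Hence $b(e)\geq c\,b(R_w^{-1}e)-O(1)$ for all words with $|w|\leq d$. By irreducibility and compactness, these vectors $R_w^{-1}e$ include a basis $e_1,\dots,e_d$ whose determinant is bounded away from zero, uniformly in $e$. Use this basis as coordinates. Joint entropy is at least the sum of the entropies of each coordinate given all the others, so
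\[
H(\nu,\mathcal D_m)\geq\sum_{i=1}^d(m-b(e_i))-O(1).
\]
Since $\alpha<d$, there is therefore $\kappa\in(0,1)$ such that, for all large $m$ and all $e$,
\begin{equation}\label{ent2}
H(\pi_e\nu,\mathcal D_m)\geq(\alpha-1+\kappa)m.
\end{equation}

\emph{Step 2: good cubes.} Translate the dyadic grids by a uniform random vector in $[0,1]^d$. For $Q\in\mathcal D_T$, let $\nu_Q$ be the normalised restriction of $\nu$ to $Q$. Call the cubes of $\mathcal D_{T+m}$ inside $Q$ its \emph{children}. Group them into \emph{$e$-tubes} according to the cube of mesh $2^{-T-m}$ in $e^\perp$ which contains the projection of their centre. Call $Q$ \emph{good} if, for every $e$, the $\nu_Q$-entropy of the child given its $e$-tube is at most $(1-\kappa/3)m$.

Write $\nu$ as an average of measures $w\nu$ with $\Lip(w)\asymp2^{-T-\sqrt m}$. Each $w(F)$ is cut by $\mathcal D_T$ with probability $O(2^{-\sqrt m})$. So, outside cubes of expected total mass $o(1)$ as $m\to\infty$, a proportion $1-o(1)$ of $\nu_Q$ is an average of uncut measures $w\nu$. For these $Q$, concavity and \eqref{ent2} give
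\[
H(\pi_e\nu_Q,\mathcal D_{T+m})\geq(\alpha-1+\kappa-o(1))m\qquad\text{for all }e.
\]
By \eqref{ent1} and Markov's inequality, the cubes with $H(\nu_Q,\mathcal D_{T+m})\leq(\alpha+\kappa/2)m$ have total mass at least $c$. So there is $c_1>0$ such that, for large $m$ and all $T\geq0$, the good cubes have expected total mass at least $c_1$.

Call a child \emph{$e$-heavy} if it has positive mass and carries at least a proportion $2^{-(1-\kappa/6)m}$ of the mass of its $e$-tube. Each $e$-tube has $O(2^m)$ children, of which at most $2^{(1-\kappa/6)m}$ are $e$-heavy. If $Q$ is good, Markov's inequality shows that its $e$-heavy children have $\nu_Q$-mass at least $\kappa/6$.

\emph{Step 3: the set $A$.} Let $T=\lfloor-\log_2(Mr)\rfloor$ and $q=\lfloor m^{-1}\log_2M\rfloor$. Fix a translation for which the mass of the good cubes, averaged over the levels $T+im$ with $0\leq i<q$, is at least $c_1$. With $\nu$-probability at least $c_1/2$, a point lies in good cubes at $c_1q/2$ or more of these levels.

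Fix a finite $2^{-m}$-net of unit vectors. For each $e$, the indicators of passing to an $e$-heavy child, minus their conditional expectations, are bounded martingale differences. Put $c_2=c_1\kappa/24$. If $q$ is large in terms of $m$, Chebyshev's inequality shows that, with probability at least $c_1/4$, a point passes to an $e$-heavy child at least $c_2q$ times for every $e$ in the net. Let $A$ be the set of such points. It is a union of cubes of $\mathcal D_{T+qm}$, whose side lies between $r$ and $2^{m+1}r$.

Given a segment of length $Mr$, choose $e$ in the net nearest to its direction. Only $O(1)$ cubes of $\mathcal D_T$ come within $4r$ of the segment. In any cube, the children within $4r$ of the segment lie in $O(1)$ $e$-tubes. There are at most $2^q$ choices for the set of $e$-heavy steps. So at most
\[
O(1)^{q+1}\,2^{qm(1-c_2\kappa/6)}
\]
cubes of $A$ come within $4r$ of the segment, and each accounts for length $O_m(r)$. Fixing $m$ large, and then $M_0$ large, proves the lemma.
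\end{proof}

Put $a=c_0\Prob(|Z|\leq1)$, so that
\begin{equation}\label{hit}
\Prob\big(X'+rZ\in A(r,M)^{(r)}\big)\geq a.
\end{equation}
Let $\mathsf K\leq O(d)$ be the closure of the rotation group, and let $\mathsf K^\circ$ be its identity component.

\subsubsection*{Case 1: $\mathsf K^\circ$ is abelian}

This case is due in essence to \cite{KK,OAI}, and we include a short derivation. We use \cite[Lemma 2.2]{KK}: if $P,Q$ are independent finitely supported real random variables, with independent copies $P',Q'$, then
\begin{equation}\label{kk}
\int_\R H(\mathbf 1_{P\leq x}\mid P+Q)\,dx\leq9\big(\E|P-P'|+\E|Q-Q'|\big).
\end{equation}

Let $U$ be a finitely supported random vector, independent of $X'$, whose support has diameter at most $\sqrt d$. Let $w_k$ be the supremum of $\Prob(2^{-k}\leq|U-U'|<2^{1-k})$ over exchangeable pairs $(U,U')$. We claim that
\begin{equation}\label{pairs}
\sum_kw_k=O\big(1+I(U;U+X')\big).
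\end{equation}
Fix an even $M\geq M_0$ with $2M^{-c_0}\leq a/2$. Let $r=2^{-k}\leq1/M$, let $r\leq|y|<2r$, and put $W=X'+rZ$. At most $M^{1-c_0}$ of the points $W+jy$ with $0\leq j<M/2$ lie in $A(r,M)^{(r)}$. So one of them does so with probability at most $a/2$. By \eqref{hit}, the laws of $W$ and $W+y$ are at total variation distance at least $a/M$.

Apply Lemma \ref{info} to translation by $U$, taking $V$ to be the unordered pair $\{U,U'\}$. By Pinsker's inequality and part (3) of that lemma, $J(2^{-k})-J(M'2^{-k})\geq cw_k$ for a large constant $M'$. Summing over $k$ proves \eqref{pairs}.

Now let $U_1,\dots,U_m$ be independent copies of $U$, with sum $\Sigma$. Take independent uniformly translated grids of mesh $2^{-j}$ for $j\geq0$, and let $\mathcal P_j$ be the common refinement of the first $j+1$ of them. Given their $\mathcal P_{j-1}$-cells, the $U_i$ remain independent. The next grid cuts each coordinate axis with intensity $2^j$. Apply \eqref{kk} to each coordinate of each $U_i$ and of $\Sigma-U_i$. It shows that the expected entropy of the $\mathcal P_j$-cells, given $\Sigma$ and the $\mathcal P_{j-1}$-cells, is
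\[
O\big(m^22^j\,\E|U-U'|\big)=O\Big(m^2\sum_{k\geq j-O(1)}2^{j-k}w_k\Big),
\]
where $U'$ is a conditionally independent copy of $U$ given its $\mathcal P_{j-1}$-cell. The $\mathcal P_0$-cells have entropy $O(m)$. Summing over $j$ bounds $H(U_1,\dots,U_m\mid\Sigma)=mH(U)-H(\Sigma)$, and \eqref{pairs} gives
\begin{equation}\label{abel}
H(U)\leq H(\Sigma)/m+O(m)\big(1+I(U;U+X')\big).
\end{equation}

Let $L\geq2$ divide $n$. Split the word defining $g$ into blocks of length $L$, and let $\zeta$ list their linear parts. The linear parts generate a virtually abelian group, which has polynomial growth, so $H(\zeta)=O(nL^{-1}\log L)$. Condition on $(\xi,\zeta)$ and take $U=\Lip(g)^{-1}R_g^{-1}g(0)$. This is a sum of $n/L$ terms, each taking at most $N^L$ values, so $\Sigma$ takes at most $(m+1)^{N^Ln/L}$ values. Also $I(g;X\mid\xi,\zeta)\leq I(g;X\mid\xi)=o(n)$. Averaging \eqref{abel} and letting $n\to\infty$, we get
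\[
h-\alpha\chi\leq O(L^{-1}\log L)+N^L\,\frac{\log(m+1)}m.
\]
Letting $m\to\infty$ and then $L\to\infty$ completes Case 1.

\subsubsection*{Case 2: $\mathsf K^\circ$ is not abelian}

Here sums of independent copies of $g$ need not have small entropy, and we argue differently. We show that the values of $g$ are separated from one another at only polynomially many scales, so that an error $n^{-B}$ at each scale is harmless. Lemma \ref{thin} and a random rotation then let us tell nearby values of $g$ apart with an error this small.

Let $\|\cdot\|$ denote the largest absolute value of a matrix entry.

\begin{lma}\label{scales}
There is a constant $B_0$ such that, for $n\geq2$, the non-zero distances $\|g_1-g_2\|$ between points of $\mathrm{supp}\,\mu^{*n}$ meet at most $n^{B_0}$ of the intervals $[2^j,2^{j+1})$.
\end{lma}

\begin{proof}
Each distance has the form $|\langle\omega,v\rangle|$. Here $\omega\in\R^q$ lists the $q=n^{O(1)}$ monomials of degree at most $n$ in the entries of the generators, and $v\in\mathbb Z^q$ has entries bounded by $b=2(d+1)^n$. List these vectors $v$ in increasing order of $|\langle\omega,v\rangle|$, and select each one which is not in the span of its predecessors. At most $q$ are selected. If $v_1,\dots,v_i$ are those selected no later than $v$, then by Cramer's rule $v$ is a combination of them with coefficients at most $q!\,b^q$ in absolute value. Thus
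\[
|\langle\omega,v_i\rangle|\leq|\langle\omega,v\rangle|\leq q\,q!\,b^q\,|\langle\omega,v_i\rangle|,
\]
and $\log(q\,q!\,b^q)=n^{O(1)}$.
\end{proof}

The group $\mathsf S=[\mathsf K^\circ,\mathsf K^\circ]$ is compact, connected, semisimple, non-trivial and normal in $\mathsf K$. By irreducibility it fixes no non-zero vector. Let $\sigma$ be an independent Haar random element of $\mathsf S$, and give $\mathsf K$ the operator norm metric.

\begin{lma}\label{mix}
Let $u\sim\mu^{*\ell}$. For every $B$ and every $1$-Lipschitz $f:\mathsf K\to\R$, we have $|\E f(R_u^{-1})-\E f(\sigma R_u^{-1})|=O_B(\ell^{-B})$.
\end{lma}

\begin{proof}
We use the following result of Varj\'u \cite[Corollary 7]{Va}. Let $\eta$ be a probability measure on $\mathsf S$ whose support contains the identity and generates a dense subgroup. Then there are $c,b>0$ such that
\[
\|\eta*f\|_2\leq1-c\log^{-b}(2+\|f\|_{\mathrm{Lip}})
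\]
for all Lipschitz $f$ on $\mathsf S$ with mean zero and $\|f\|_2=1$.

The rotation parts of words are dense in $\mathsf K$. Every element of $\mathsf S$ is a commutator, and the pairs generating a dense subgroup of $\mathsf S$ contain a non-empty open set. So there are finitely many words, with rotation parts in $\mathsf K^\circ$, whose rotational commutators generate a dense subgroup of $\mathsf S$. Concatenate these words in all possible orders. The results have a common length $p$, and their rotation parts lie in one coset of $\mathsf S$. Thus the rotation part of $\mu^{*p}$ dominates a positive multiple of a left translate of a measure $\eta$ as above.

Subtracting coset averages, we may assume that $f$ has mean zero on each coset of $\mathsf S$. The operator $\mathcal Tf(x)=\int f(R_w^{-1}x)\,d\mu^{*p}(w)$ preserves this property and the Lipschitz bound. Apply Varj\'u's estimate on each coset where the $L^2$ norm exceeds $\varepsilon<1/2$. This gives
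\[
\|\mathcal T^{j+1}f\|_2^2\leq\big(1-c\log^{-b}(1/\varepsilon)\big)\|\mathcal T^jf\|_2^2+\varepsilon^2.
\]
Taking $\varepsilon$ to be an arbitrary negative power of $\ell$, we see that $\|\mathcal T^{\lfloor\ell/p\rfloor}f\|_2$ decays faster than every power of $\ell$. By the Lipschitz bound, so does the supremum norm. The remaining steps of the walk do not increase that norm.
\end{proof}

We need two more estimates. The first is that, for every non-zero affine map $\Delta$,
\begin{equation}\label{plane}
\nu\{x:|\Delta(x)|\leq\varepsilon\|\Delta\|\}=O(\varepsilon^c).
\end{equation}
Indeed, the affine hull of $F$ is invariant and is not a point, so it is $\R^d$. Hence there is $p$ such that, for every hyperplane, some $w(F)$ with $|w|=p$ is at distance at least $c$ from it. Applying this to successive blocks of $p$ letters shows that the $\varepsilon$-neighbourhood of any hyperplane has mass $O(\varepsilon^c)$. This gives \eqref{plane}.

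The second is that, for $A=A(r,M)$ and all $x\in\R^d$,
\begin{equation}\label{orbit}
\Prob\big(x+r\sigma y\in A^{(3r)}\big)=O(M^{-c_0})\qquad\text{whenever }|y|\geq M^2.
\end{equation}
To see this, choose $W$ of operator norm $1$ in the Lie algebra of $\mathsf S$ with $|Wy|\geq c|y|$. We may replace $\sigma$ by $\sigma e^{\tau W}$, where $\tau$ is uniform in $[0,M/|y|]$. Then $r\sigma e^{\tau W}y$ is within $r$ of $r\sigma(y+\tau Wy)$. Given $\sigma$, the latter is uniform on a segment of length between $cMr$ and $Mr$, so Lemma \ref{thin} applies.

Put $\ell=\lfloor\sqrt n\rfloor$. Write $X'=u(X'')$ and $u=u_1u_2$, where $u_1,u_2\sim\mu^{*\ell}$ and $X''\sim\nu$ are independent.

\begin{lma}\label{test}
Given $B,B'>0$, there is $B''>0$ such that the following holds for large $n$. Let $g_1$ be a similarity, let $0<\rho\leq\Lip(g_1)e^{-n^{2/3}}$, and put $t=\rho n^{-B''}$. There are sets $E=E(g_1,u)$ such that
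\[
\Prob(g_1uX''+tZ\in E\mid u)\geq a\qquad\text{and}\qquad\Prob(g_2uX''+tZ\in E)\leq n^{-B'}
\]
for every $g_2$ with $\rho n^{-B-1}\leq\|g_2-g_1\|\leq\rho n^B$.
\end{lma}

\begin{proof}
Let $M$ be a power of $n$, to be chosen, and let $r=t/\Lip(g_1u)$. Then $Mr\leq1$ for large $n$. Put $A_r=A(r,M)$ and $E=g_1u(A_r^{(r)})$. The first inequality is \eqref{hit}.

Let $\Delta=g_2-g_1$ and $y=t^{-1}R_{g_1u_1}^{-1}\Delta(u_1(0))$. Since $|uX''-u_1(0)|=O(e^{-c\ell})$, we have $|\Delta(uX'')-\Delta(u_1(0))|\leq t$ for large $n$. So the second event implies
\begin{equation}\label{event}
X''+rZ'+rR_{u_2}^{-1}y\in A_r^{(2r)},
\end{equation}
where $Z'=R_{g_1u}^{-1}Z$ is independent of $(u,X'')$. We have $|y|=O(n^{B+B''})$. By \eqref{plane}, $|y|\geq M^2$ outside an event of probability $O((M^2n^{B+1-B''})^c)$.

Fix $X''$, $Z'$ and $u_1$ with $|y|\geq M^2$. Then $r$ has at most $(\ell+1)^N$ possible values. For each fixed value, the indicator of \eqref{event}, viewed as a function of $R_{u_2}^{-1}$, is dominated by a $|y|$-Lipschitz function which is in turn dominated by the corresponding indicator for $A_r^{(3r)}$. Lemma \ref{mix}, \eqref{orbit} and a union bound over $r$ show that \eqref{event} has probability $O((\ell+1)^NM^{-c_0})$. It remains to choose the exponent of $M$ large, and then $B''$ large.
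\end{proof}

Fix a value of $\xi$, and let $\theta$ be the conditional law of $g$. Its support consists of maps with a common ratio $\lambda$ and has diameter $O(\lambda)$. Its atoms have mass at least $e^{-O(n)}$. We show that, uniformly in $\xi$,
\begin{equation}\label{goal}
H(\theta)=O\big(I_\theta(g;X\mid u)+n^{2/3}\big).
\end{equation}
This completes the proof of Theorem \ref{measures}, because $I(g;X\mid\xi,u)\leq I(g;X\mid\xi)+H(u)=o(n)$.

Let $\rho_j=\lambda e^{-n^{2/3}}n^{-j}$ for $j\geq0$. Write $\mathcal B(g,\rho)$ for the closed $\|\cdot\|$-ball, and put
\[
L_j=\int\log\frac{\theta(\mathcal B(g,\rho_j))}{\theta(\mathcal B(g,\rho_{j+1}))}\,d\theta(g).
\]
The support of $\theta$ is covered by $e^{O(n^{2/3})}$ cubes of side $\rho_0$, so $H(\theta)\leq\sum_jL_j+O(n^{2/3})$. By Lemma \ref{scales}, at most $2n^{B_0}$ of the $L_j$ are non-zero.

Fix an integer $B\geq B_0+1$, and put $B_1=B+(B+1)(d+1)^2$ and $B'=B+B_1$. Take $B''$ from Lemma \ref{test}, and let $J(t)=I_\theta(g;X_t\mid u)$. We claim that
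\begin{equation}\label{window}
J(\rho_jn^{-B''})-J(\rho_jn^{2B})\geq cL_j-O(n^{1-B}).
\end{equation}
The intervals $[\rho_jn^{-B''},\rho_jn^{2B}]$ have bounded overlap. So summing \eqref{window} over the $j$ with $L_j\neq0$ gives \eqref{goal}.

To prove the claim, write $\rho=\rho_j$, $t=\rho n^{-B''}$ and $t'=\rho n^{2B}$. In the space of matrices, take a uniformly translated grid of \emph{large} cubes of side $\rho n^B$, and subdivide it into \emph{small} cubes of side $\rho/n$. Let $p$ be the $\theta$-mass of the small cube containing $g$, divided by that of the large cube containing $g$. We always have $\log(1/p)=O(n)$. Outside an event of probability $O(n^{-B})$, the following all hold:
\begin{itemize}
\item[(i)] $\mathcal B(g,\rho)$ lies in the large cube of $g$;
\item[(ii)] $\mathcal B(g,\rho n^{-B-1})$ lies in the small cube of $g$;
\item[(iii)] $p\geq n^{-B_1}$.
\end{itemize}
By (i), $\E\log(1/p)\geq L_j-O(n^{1-B})$. Since $x\log(1/x)\leq1-x$, the entries of a probability vector which are at most $1/2$ contribute a fixed proportion of its entropy. Therefore
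\begin{equation}\label{half}
\E\big[\mathbf 1_{p\leq1/2}\log(1/p)\big]\geq cL_j-O(n^{1-B}).
\end{equation}

Choose one representative from each small cube of positive mass inside the large cube of $g$. In the small cube of $g$ choose $g$ itself, and in the others sample independently from $\theta$ conditioned on the cube. Let $V$ record the grid and the set of representatives. Given $V$, the map $g$ equals each representative with probability the relative mass of its small cube. Lemma \ref{info} (3) gives $I(g;X_{t'}\mid V,u)=O(n^{-2B})$.

Let $P$ be the law of $X_t$ given $(g,u)$, and $Q$ its law given $(V,u)$. Then $I(g;X_t\mid V,u)=\E D(P\|Q)$. With $E=E(g,u)$ from Lemma \ref{test}, we have $P(E)\geq a$ and $Q(E)=pP(E)+\tau$, where $\tau$ is the contribution of the other representatives. When (ii) holds, the average of $\tau$ over $u$ is at most $n^{-B'}$. By (iii) and Markov's inequality, $Q(E)/P(E)\leq3p/2$ outside an event of probability $O(n^{-B})$.

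The function $\psi(x)=x-1-\log x$ is non-negative, and is decreasing on $(0,1]$. Passing to the partition $\{E,E^c\}$ gives $D(P\|Q)\geq P(E)\psi(Q(E)/P(E))$. So, outside the exceptional event, $p\leq1/2$ implies
\[
D(P\|Q)\geq a\,\psi(3p/2)\geq c\log(1/p).
\]
Together with \eqref{half} and Lemma \ref{info} (2), this proves \eqref{window}. \hfill\qed

\subsection{Proof of Proposition \ref{var}}\label{secvar}

We look for a large set of distinct maps such that, once a short suffix is attached to each, the first factor can usually be recovered from a long random product. The ingredients are generic connecting words in the spirit of Abels, Margulis and Soifer \cite{AMS}, an algebraic form of Kaimanovich's ray approximation \cite{Ka}, and a Liouville inequality.

Let $G\leq GL_{d+1}(\mathbb C)$ be the Zariski closure of $\Gamma$, which is a group. If the rotation group is finite, put $G_0=G$. Otherwise let $G_0$ be the identity component of $G$. In both cases $\Gamma_0=\Gamma\cap G_0$ is Zariski dense in $G_0$. By a \emph{factor} we mean a composition factor of one of the $G_0$-modules $\wedge^j\mathbb C^{d+1}$. Let $\mathcal R$ be the finite family consisting of these exterior powers and their factors. Fix bases adapted to composition series. Let $\K$ be a field, generated by $\mathrm i$ and finitely many real numbers, which contains the entries of these bases and the entries and ratios of the $S_i$.

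\subsubsection*{Heights}

We use the product formula for finitely generated fields; see \cite[Chapter 3]{CM}. Choose a real transcendence basis $\tau_1,\dots,\tau_e$ of $\K$, and put $z_j=(\tau_j-\mathrm i)/(\tau_j+\mathrm i)$. Then $|z_j|=1$, and $\K$ is a finite extension of $\mathbb Q(z_1,\dots,z_e)$. On this subfield take the following absolute values:
\begin{itemize}
\item the $p$-adic Gauss norms, with counting measure;
\item the absolute values $M(P)^{-\mathrm{ord}_P(\cdot)}$, with counting measure, where $P$ runs over the non-constant irreducible integer polynomials up to sign and $M(P)\geq1$ is the Mahler measure;
\item the moduli of evaluations at algebraically independent points of the unit torus, with Haar measure.
\end{itemize}
Extend them to $\K$, weighting by local degrees. We obtain a measure space $(\Omega,dv)$ of absolute values, whose archimedean part has finite measure. For $x\in\K^\times$ the function $\log|x|_v$ is integrable, and
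\begin{equation}\label{product}
\int\log|x|_v\,dv=0.
\end{equation}
This follows from unique factorisation and taking norms.

By the implicit function theorem, almost every point of the torus near $(z_1,\dots,z_e)$ gives an embedding $\K\to\mathbb C$ which is close to the inclusion on the entries of the $S_i$. So there are $\lambda<1$ and a set $\Omega_0$ of complex embeddings, of positive measure, under which all the $S_i$ are $\lambda$-Lipschitz and map one fixed ball about $0\in\mathbb C^d$ into itself.

Let $\|\cdot\|_v$ be the operator norm for the Euclidean norm if $v$ is archimedean, and for the maximum norm otherwise. An affine map $u$ defined over $\K$ has $\|u\|_v\geq1$, and we put $\hgt(u)=\int\log\|u\|_v\,dv$. There is a constant $b_1$ such that $\hgt(w^{-1}uw)\leq\hgt(u)+b_1|w|$ for all words $w$.

\begin{lma}\label{liouville}
There is $b_0>0$ with the following property. Let $w$ be a non-empty word with fixed point $x_w$, and suppose that $uw^m\gamma=w^m\gamma'$ with $\gamma,\gamma'\in\Gamma$. Then either $u(x_w)=x_w$, or $\hgt(u)\geq b_0m|w|-O_w(1)$.
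\end{lma}

\begin{proof}
For $v\in\Omega_0$, the points $w^m\gamma(0)$ and $w^m\gamma'(0)$ are within $O(\lambda^{m|w|})$ of $x_w$. So $|u(x_w)-x_w|_v=O(\|u\|_v\lambda^{m|w|})$. For all other $v$, $\log|u(x_w)-x_w|_v$ is at most $\log\|u\|_v$ plus an integrable function depending only on $w$. Now apply \eqref{product} to a non-zero coordinate of $u(x_w)-x_w$.
\end{proof}

Put $a(g)=\sum_j\int\log\|\wedge^jg\|_v\,dv$ and $\partial(g,x)=a(g)+a(x)-a(gx)\geq0$.

\begin{lma}\label{ray}
If $g,g',x,x'\in\Gamma$ and $gx=g'x'$, then
\[
\hgt(g^{-1}g')=O\Big(1+\partial(g,x)+\partial(g',x')+\sum_j\int\Big|\log\frac{\|\wedge^jg\|_v}{\|\wedge^jg'\|_v}\Big|\,dv\Big).
\]
\end{lma}

\begin{proof}
Fix $v$ and put $k=d+1$. Let $\delta$ and $\delta'$ be the integrands of $\partial(g,x)$ and $\partial(g',x')$ at $v$. Each is a sum over $j$ of non-negative terms. We use the singular value decomposition, or the Smith normal form if $v$ is ultrametric. Multiplying $g,g'$ on the left and $x,x'$ on the right by isometries, we may assume that $y=gx$ is diagonal, with entries of decreasing absolute value.

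Let $\sigma_1\geq\dots\geq\sigma_k$ be the singular values of $g$, and let $g_j$ consist of the last $k-j$ rows of $g=yx^{-1}$. Then
\[
\|\wedge^{k-j}g_j\|_v\leq\frac{|\det y|_v}{\|\wedge^jy\|_v}\cdot\frac{\|\wedge^jx\|_v}{|\det x|_v}\leq e^\delta\sigma_{j+1}\cdots\sigma_k.
\]
The $i$th singular value of a matrix is its distance from the matrices of rank less than $i$. Hence the $i$th singular value of $g_j$ is at least $\sigma_{j+i}$, and so $\|g_j\|_v\leq e^\delta\sigma_{j+1}$. Thus row $i$ of $g$ has norm at most $e^\delta\sigma_i$. By Cramer's rule, the entries in column $i$ of $g^{-1}$ are at most $e^{k\delta}/\sigma_i$. In the same way, row $i$ of $g'$ has norm at most $e^{\delta'}\sigma_i'$. Therefore
\[
\log\|g^{-1}g'\|_v\leq k\delta+\delta'+\max_i\log(\sigma_i'/\sigma_i),
\]
up to an additive constant at archimedean $v$. Integrating over $v$ proves the lemma.
\end{proof}

\subsubsection*{Typical words}

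Fix $t'\in(t,s^*)$. Order words by length and then lexicographically, and call a word \emph{minimal} if it is the first word representing its map. Subwords of minimal words are minimal. Let $\Sigma$ be the one-sided subshift of sequences all of whose subwords are minimal.

We claim that the pressure of $t'\log\Lip(S_{i_1})$ on $\Sigma$ is non-negative. If not, then for some $n$ the sum of $\Lip(w)^{t'}$ over the words of length $n$ in $\Sigma$ is less than $1$. By compactness, every minimal word is a concatenation of such words followed by a word of bounded length. So $\sum_{g\in\Gamma}\Lip(g)^{t'}<\infty$, contradicting $t'<s^*$. The variational principle now gives an ergodic measure on $\Sigma$ whose entropy $h_0$ and Lyapunov exponent $\chi_0>0$ satisfy $h_0\geq t'\chi_0$.

Form the skew product on $\Sigma\times G/G_0$ which multiplies the coset on the right by $S_{i_1}$. Lift our measure to an ergodic measure giving positive mass to the identity coset. Fix coset representatives $\gamma_q\in\Gamma$, with the identity representing $G_0$. Then $(\mathbf i,q)\mapsto\gamma_qS_{i_1}\gamma_{qS_{i_1}}^{-1}$ defines a cocycle with values in $G_0$.

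For $\rho\in\mathcal R$, let $\Lambda_\rho(v)$ be the top Lyapunov exponent of this cocycle in the representation $\rho$ and the norm $\|\cdot\|_v$. The top exponent of a block triangular cocycle is the largest of the top exponents of its diagonal blocks \cite{FK}. So $\Lambda_{\wedge^j}(v)$ is the maximum of $\Lambda_\rho(v)$ over the factors $\rho$ of $\wedge^j$. For a word $w$ in $\Gamma_0$, put
\[
\err(w)=\sum_{\rho\in\mathcal R}\int\big|\log\|\rho(w)\|_v-|w|\Lambda_\rho(v)\big|\,dv.
\]
There is an integrable function $\omega$ with $\big|\log\|\rho(w)^{\pm1}\|_v\big|\leq|w|\,\omega(v)$ for all such $w$ and $\rho$.

For infinitely many $n$, the probability of starting in the identity coset and returning to it at time $n$ is bounded below. We apply Kingman's theorem for each $v$ together with dominated convergence, and also the Birkhoff and Shannon--McMillan theorems. For these $n$ we obtain sets $\mathcal W_n$ of words of length $n$, representing distinct elements of $\Gamma_0$, such that
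\begin{equation}\label{typical}
|\mathcal W_n|\geq e^{h_0n-o(n)},\qquad\Lip(w)=e^{-\chi_0n+o(n)},\qquad\err(w)=o(n)
\end{equation}
uniformly for $w\in\mathcal W_n$.

\subsubsection*{Connecting words}

Fix a small $\varepsilon>0$. From now on implied constants are independent of $\varepsilon$ unless indicated.

\begin{lma}\label{connect}
There are a finite set $\mathcal E$ of words in $\Gamma_0$, whose matrices have the same linear span as $G_0$, and an integrable function $\omega_\varepsilon$ with the following property. Let $f$ be uniform in $\mathcal E$. For every factor $\rho$, every $v$ and all words $x,y$ in $\Gamma_0$, both
\[
\E\log\frac{\|\rho(xfy)\|_v}{\|\rho(y)\|_v}\qquad\text{and}\qquad\E\inf_{m\geq1}\frac{\log\|\rho(xf)^m\|_v}m
\]
are at least $\log\|\rho(x)\|_v-\varepsilon|x|\,\omega(v)-\omega_\varepsilon(v)$.
\end{lma}

\begin{proof}
Suppose first that the rotation group is finite. Translations act trivially on the factors, so each $\rho(x)$ is a scalar multiple of an element of a fixed finite group. Any finite spanning set $\mathcal E$ will then do.

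Otherwise $G_0$ is an irreducible variety. Choose elements of $\Gamma_0$ one at a time, avoiding finitely many proper subvarieties at each step. This gives arbitrarily large sets $\mathcal E$ such that, for each $\rho\in\mathcal R$, any $k_\rho$ elements of $\mathcal E$ map to a basis of the span of $\rho(G_0)$, where $k_\rho$ is the dimension of that span. For a factor $\rho$, the span is the full matrix algebra by Burnside's theorem. Express the matrix units in each of these finitely many bases. We find an integrable $\omega'$, depending on $\mathcal E$, such that each of the inequalities
\[
\|\rho(xfy)\|_v\geq e^{-\omega'(v)}\|\rho(x)\|_v\|\rho(y)\|_v,\qquad|\mathrm{tr}\,\rho(xf)|_v\geq e^{-\omega'(v)}\|\rho(x)\|_v
\]
fails for fewer than $k_\rho$ elements $f$. The second inequality bounds the spectral radius of $\rho(xf)$ from below. For the exceptional $f$, both quantities being averaged are at least $-\log\|\rho(xf)^{-1}\|_v$. Taking $|\mathcal E|\geq2\max_\rho k_\rho/\varepsilon$ proves the lemma.
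\end{proof}

Submultiplicativity gives matching upper bounds, and lower bounds for the factors give lower bounds for the exterior powers. Hence
\begin{equation}\label{join}
\E\err(xfy)=O\big(\err(x)+\err(y)+\varepsilon|x|\big)+O_\varepsilon(1).
\end{equation}
In the same way, for each $x$ there is $f\in\mathcal E$ such that
\begin{equation}\label{power}
m^{-1}\err((xf)^m)=O\big(\err(x)+\varepsilon|x|\big)+O_\varepsilon(1)\qquad\text{for all }m\geq1.
\end{equation}

\subsubsection*{The suffix}

The set $F_\emptyset$ lies in no hyperplane. So there are words $a_0,\dots,a_d$ in $\Gamma_0$ such that any choice of one point from each $a_i(F_\emptyset)$ is affinely independent. Apply \eqref{power} to $a_iw$, where $w$ is one sufficiently long word from \eqref{typical}. We obtain words $w_0,\dots,w_d$ with affinely independent fixed points and with $\err(w_i^m)=O(\varepsilon m|w_i|)$ for all $m$.

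Put $L=2+8b_1/b_0$ and $\eta=\varepsilon^{1/4}$, and let $n$ be as in \eqref{typical} and large in terms of $\varepsilon$. Starting from the empty word $p_{-1}$, define
\[
p_i=p_{i-1}\,f_i\,w_{j_i}^{m_i},\qquad m_i|w_{j_i}|=\eta L^in+O_\varepsilon(1)\qquad(0\leq i\leq d)
\]
as follows. First choose $f_i\in\mathcal E$ so that the bound in \eqref{join} holds for all $d+1$ possible choices of $j_i$. Then choose $j_i$ so that the point $y_i=p_{i-1}f_i(x_{w_{j_i}})$ lies outside the affine hull of $y_0,\dots,y_{i-1}$. The word $p=p_d$ satisfies $|p|=O(\eta n)$ and $\err(p)=O(\varepsilon n)$.

\begin{lma}\label{rigid}
If $up\gamma=p\gamma'$ with $\gamma,\gamma'\in\Gamma$, and $\hgt(u)\leq\sqrt\varepsilon\,n$, then $u$ is the identity.
\end{lma}

\begin{proof}
Let $0\leq i\leq d$ and $q=p_{i-1}f_i$. For small $\var\varepsilon$ and large $n$,
\[
\hgt(q^{-1}uq)\leq\sqrt\varepsilon\,n+2b_1\eta L^{i-1}n+O_\varepsilon(1)\leq\tfrac12b_0\eta L^in.
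\]
By Lemma \ref{liouville}, $q^{-1}uq$ fixes $x_{w_{j_i}}$. So $u$ fixes the affinely independent points $y_0,\dots,y_d$.
\end{proof}

\subsubsection*{The measure}

By \eqref{join} and the pigeonhole principle, there is a single $f'\in\mathcal E$ such that $\err(wf'p)=O(\varepsilon n)$ for a proportion at least $1/|\mathcal E|$ of the words $w\in\mathcal W_n$. Let $\mathcal W$ be the set of the corresponding words $wf'$. Let $\mu$ be the law of $gpf$, where $g\in\mathcal W$ and $f\in\mathcal E$ are uniform and independent.

The group generated by the support of $\mu$ contains all quotients $f_1^{-1}f_2$ of elements of $\mathcal E$, and their linear span contains $G_0$. So an invariant subspace of directions, or a common fixed point, for the support of $\mu$ would also be one for $\Gamma_0$. Since $\mathbb I$ is admissible and non-trivial, it follows that the support of $\mu$ is irreducible and non-trivial.

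Let $Y_k\sim\mu^{*k}$, and put $\Lambda=\sum_j\int\Lambda_{\wedge^j}(v)\,dv$. For each $j$ and $v$, apply Lemma \ref{connect} $k$ times to a factor of $\wedge^j$ with largest exponent. This gives
\[
\E a(Y_k)\geq k\big(|gp|\Lambda-O(\varepsilon n)\big)-O(1).
\]
So $\E a(Y_k)-\E a(Y_{k-1})\geq|gp|\Lambda-O(\varepsilon n)$ for infinitely many $k$. Fix such a $k$, and write $Y_k=gx$ with $x=pfY$ and $Y\sim\mu^{*(k-1)}$. Since $a$ is subadditive,
\[
\E\,\partial(g,x)\leq\E a(g)+a(p)+O_\varepsilon(1)+\E a(Y_{k-1})-\E a(Y_k)=O(\varepsilon n).
\]

Let $(g',x')$ be a conditionally independent copy of $(g,x)$ given $Y_k$. Both $\err(g)$ and $\err(g')$ are $O(\varepsilon n)$, so Lemma \ref{ray} gives $\E\hgt(g^{-1}g')=O(\varepsilon n)$. Also $g^{-1}g'x'=x$, and both $x$ and $x'$ begin with $p$. By Markov's inequality and Lemma \ref{rigid}, $\Prob(g\neq g')=O(\sqrt\varepsilon)$. Fano's inequality now gives $H(g\mid Y_k)\leq H(g\mid g')=O(\sqrt\varepsilon\,n)$. Therefore
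\[
H(Y_k)-H(Y_{k-1})=I(g,f;Y_k)\geq\log|\mathcal W|-O(\sqrt\varepsilon\,n).
\]
The left side decreases to $h(\mu)$ as $k\to\infty$. Thus
\[
h(\mu)\geq n\big(h_0-O(\sqrt\varepsilon)\big)\qquad\text{and}\qquad\chi(\mu)\leq n\big(\chi_0+O(\eta)\big).
\]
Since $h_0\geq t'\chi_0$, the proposition follows by taking $\varepsilon$ small. \hfill\qed

\subsection{Proof of Proposition \ref{example}}\label{secex}

Identify $\R^4$ with $\mathbb C^2$. Put $\varpi=2+\mathrm i$ and $\beta=\overline\varpi/\varpi^3$, so that $|\beta|=1/5$. Let $\mathcal A\ni0$ be a complete set of residues of $\mathbb Z[\mathrm i]$ modulo $\varpi^3$, which has $125$ elements, and let $\mathcal B=\{0,\pm1,\pm\mathrm i\}$. For a large integer $k$, take the maps
\[
S_{a,b}(x,y)=(\beta x+a,\ \overline\beta y+b)\quad(a\in\mathcal A,\ b\in\mathcal B),\qquad T(x,y)=\overline\beta^{\,k}(y,x).
\]
They have no common fixed point. Since $5\beta$ is not a root of unity, the rotation parts of $S_{a,b}$ and $T^2$ generate a dense subgroup of the diagonal torus. The only proper invariant subspaces of this torus are the two coordinate planes, and $T$ exchanges them. So the system is irreducible.

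\emph{The dimension of $F_\emptyset$.} Fix a \emph{pattern}, that is, a word in the letters $S$ and $T$ with the digits $a,b$ left unspecified. Each coordinate of the image of $0$ is obtained by composing \emph{rich} steps $z\mapsto\beta z+a$ and \emph{poor} steps $z\mapsto\overline\beta z+b$. Each letter $S$ gives a rich step in one coordinate and a poor step in the other. Each letter $T$ gives $k$ poor steps in both.

Consider one coordinate, and read its steps from the left. Begin a \emph{run} at the first rich step. Continue it for as long as the numbers $r$ of rich steps and $q$ of poor steps in the run satisfy $3q\leq r$. Begin the next run at the next rich step, and so on. There are at most $1+\#T$ runs.

The composition of the steps in a run has a bounded translation part. This translation part lies in $\varpi^{-3r}\mathbb Z[\mathrm i]$, because $\beta^{r'}\overline\beta^{\,q'}=\overline\varpi^{\,r'-3q'}\varpi^{q'-3r'}$. So it takes $O(5^{3r})$ values. For a run which stops before the end of the word we have $r<3q+3$, and this bound is $O(5^{8r/3+q})$. For a run reaching the end of the word, we instead cover the possible translation parts by $O(5^{2(r+q)})$ discs of radius $5^{-r-q}$. As $3q\leq r$, this is again $O(5^{8r/3+q})$. Each poor step outside the runs offers at most $5$ choices.

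Multiplying the bounds for the two coordinates, we see that the images of $F_\emptyset$ under the words with the given pattern are covered by at most
\[
K^{1+\#T}\,5^{(11/3)\#S+2k\#T}
\]
balls of radius $5^{-\#S-k\#T}$, where $K$ is independent of $k$. Put $\sigma=3.7$, and choose $k$ so that $5^{11/3-\sigma}+K5^{k(2-\sigma)}\leq1$. Summing over the patterns whose ratio first drops below $\delta$ gives $N_\delta(F_\emptyset)=O(\delta^{-\sigma})$. Hence $\bd F_\emptyset\leq3.7$.

\emph{The dimension of $F_C$.} Let
\[
C=\{0\}\cup\{|m|^{-16/15}m:\ m\in\mathbb Z^4\setminus\{0\}\}.
\]
The points with $|m|\leq R$ number about $R^4$ and are $cR^{-16/15}$-separated. The rest lie in a ball of radius $R^{-1/15}$. So $\bd C=15/4$.

Consider the $5^{4n}$ words of length $n$ in the maps $S_{a,b}$. Distinct strings of digits $a$ give translation parts whose first coordinates are distinct elements of $\varpi^{-3n}\mathbb Z[\mathrm i]$, as one sees from the $\varpi$-adic valuation. Distinct strings of digits $b$ give second coordinates at least $5^{-n}$ apart. So all $5^{4n}$ translation parts are $5^{-3n/2}$-separated.

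The ball of radius $5^{-n/2}/10$ about $0$ contains a $c5^{-8n}$-separated subset of $C$ with at least $c5^{30n}$ points. Its images under these words form a $c5^{-9n}$-separated subset of $F_C$ with at least $c5^{34n}$ points. Therefore $\lbd F_C\geq34/9>15/4$. \hfill\qed

\end{document}
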